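\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{parag}[thm]{}
\renewcommand{\P}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title{Anticanonical $K3$ surfaces and the Picard number of weak Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a weak Fano threefold with Gorenstein canonical singularities, in particular a smooth one, has Picard number at most $190$. The bound is attained by a smooth threefold of degree $2$, obtained from a crepant resolution of $\P(1,6,14,21)$ by $170$ blow-ups of rational curves. The proof counts the components of the degenerate members of an anticanonical pencil.
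\end{abstract}

\section{Introduction}

A smooth complex Fano threefold has degree at most $64$ and Picard number at most $10$ \cite{MM}. Its degenerations, and the extensions of $K3$ surfaces, lead to Fano threefolds with Gorenstein canonical singularities. The crepant models of the latter are \emph{weak Fano}: their anticanonical class is nef and big. These varieties form a bounded family \cite{KMMT}, but they are not classified, and one first asks what replaces the numbers $64$ and $10$.

For the degree the answer is $72$, by Prokhorov \cite{Pr}; see \cite{JZZ} for the non-Gorenstein case. For the Picard number, the explicit bounds we know of require further assumptions: toric, where the maximum is $35$ \cite{CHNP}; pseudo-index at least $2$ \cite{CJR}; or restrictions on the singularities of the anticanonical model \cite{Kal,DN}. We settle the general case.

\begin{thm}\label{T:main}
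Let $X$ be a complex weak Fano threefold with Gorenstein canonical singularities, and $e(X)$ the number of crepant exceptional divisors over $X$. Then
\[
\rho(X)\le \operatorname{rk}\operatorname{Cl}(X)+e(X)\le 190.
\]
If the sum equals $190$, then $X$ is rational, $-K_X^3=2$, and $|-K_X|$ has base points. There exist smooth weak Fano threefolds with $\rho=190$.
\end{thm}

Dedieu and Sernesi \cite{DS} study the fourteen Gorenstein weighted projective $3$-spaces through their anticanonical $K3$ surfaces, and return to threefolds by graded deformations in the manner of Pinkham \cite{Pi}. We apply these two principles to arbitrary weak Fano threefolds. The first two spaces in their list are those of maximal degree. It is the last one, $\P(1,6,14,21)$, which governs the Picard number.

Resolving an anticanonical pencil gives a $K3$ fibration over $\P^1$ whose Hodge bundle has degree one. An inequality obtained by Poisson summation shows that the fibres with infinite monodromy cannot have enough components to exceed the bound. A reducible fibre with finite monodromy allows us to degenerate the fibration to an isotrivial one. Only three isotrivial fibrations are large enough, and their relevant graded deformations are pencils on $\P(1,6,14,21)$. The theorem then becomes a computation in the lattice $E_{10}$, in which $190$ appears as $251-61$.

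Several ingredients come from other work. Successive blow-ups along an anticanonical $K3$ surface are used in \cite{CHNP,Lee}, and isotrivial fibrations in \cite{KL}. Counting divisors by ages is due to Ito and Reid \cite{IR}, and equivariant Kulikov models are studied in \cite{HN}. Section~\ref{S:theta} uses the Kudla--Millson form \cite{KM} and Kudla's Green function \cite{Ku}; boundary terms of the same shape occur in \cite{EGT}. For the related problem on elliptic Calabi--Yau threefolds, see \cite{BL}.

In \S\ref{S:pencils} we study pencils on $\P(1,6,14,21)$. Sections~\ref{S:local} and \ref{S:theta} provide the local count and the global inequality, which are combined in \S\ref{S:cusps}. The computations with automorphisms are in \S\ref{S:aut}. The upper bound is proved in \S\ref{S:deg}, and \S\ref{S:ex} contains the examples.

\section{Anticanonical pencils and the space $\P(1,6,14,21)$}\label{S:pencils}

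\begin{parag}
A \emph{$K3$ pair} $(Y,S)$ consists of a rationally connected, $\Q$-factorial projective threefold $Y$ with terminal Gorenstein singularities, and a smooth $K3$ surface $S\in|-K_Y|$. We put $L=-K_Y|_S$. Since $H^1(\mathcal O_Y)=0$, the lines through $[S]$ in $|-K_Y|$ correspond to the divisors $C\in|L|$.

A \emph{$K3$ pencil} is a $\Q$-factorial projective threefold $Z$ with terminal Gorenstein singularities, together with a morphism to $\P^1$ whose general fibre is an anticanonical $K3$ surface. We regard the Picard group $M$ of the generic fibre as a sublattice of that of a general fibre. If $r$ is its rank and the fibre over $p$ has $c_p+1$ components, then
\begin{equation}\label{E:rho}
\rho(Z)=1+r+\sum_p c_p,\qquad r\le 20.
\end{equation}
\end{parag}

\begin{parag}\label{p:blow}
Let $(Y,S)$ be a $K3$ pair, and blow up an integral curve $\Gamma\subset S$. The result is a $K3$ pair with the same surface $S$, and with $L$ replaced by $L-\Gamma$. Each singular point $\{\gamma(z,w)=0\}$ of $\Gamma$ creates one singular point $xy=\gamma(z,w)$.

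Write $C\in|L|$ as a sum $C_1+\dots+C_\ell$ of integral curves, repetitions allowed. Blowing these up in turn gives a $K3$ pencil $Z(Y,C)$, whose fibres correspond to the points of the line defined by $C$.

Let $\mu(Y)$ be the sum of the Milnor numbers of $Y$, and set
\[
h(Y)=\tfrac12\bigl(b_3(Y)+\mu(Y)\bigr)\ge0 .
\]
\end{parag}

\begin{lemma}\label{L:h}
For $Z=Z(Y,C)$ one has $\rho(Z)=\rho(Y)+\ell$ and $h(Z)=h(Y)+\sum p_a(C_i)$, and the classes of the $C_i$ lie in $M$. Two such pencils which are birational over $\P^1$ have the same $\rho$, $h$ and $M$.
\end{lemma}

\begin{proof}
By \cite[Thm.~3.2]{NS}, $b_2(Y)=b_4(Y)=\rho(Y)$. So the Euler number satisfies $\chi-\mu=2+2\rho-2h$. Blowing up $\Gamma$ increases $\rho$ by $1$, and $\chi-\mu$ by $\chi(\Gamma)-\mu(\Gamma)=2-2p_a(\Gamma)$. The exceptional divisor cuts out $\Gamma$ on $S$. Finally, birational $K3$ pencils are connected by flops, which preserve $\rho$, $\chi$ and the analytic singularities \cite{Ko1}.
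\end{proof}

\begin{parag}\label{p:P}
Let $\P=\P(1,6,14,21)$, with coordinates $z,v,x,y$; this is \#14 in \cite[Table~1]{DS}. It has curves of $A_1$, $A_2$ and $A_6$ singularities, and $1+3+6$ crepant divisors centred at its vertices. A projective crepant toric resolution $\widetilde\P$ therefore has $\rho=20$ and $h=0$.

On the chart $z=1$ consider a polynomial
\[
f=y^2-x^3-v^7+(\text{terms of weight}<42).
\]
The anticanonical surface $f=0$ in $\widetilde\P$ is smooth at infinity. There it contains ten $(-2)$-curves: a chain $\alpha_1,\dots,\alpha_9$, and $\alpha_{10}$ meeting $\alpha_7$. The curve $\alpha_7$ lies over $z=0$ and the others are exceptional. They span the unimodular lattice $E_{10}=U\oplus E_8$. The function $v$ defines an elliptic fibration with section $\alpha_1$, whose fibre at infinity is the $\mathrm{II}^*$ configuration
\[
E=\alpha_2+2\alpha_3+3\alpha_4+4\alpha_5+5\alpha_6+6\alpha_7+4\alpha_8+2\alpha_9+3\alpha_{10}.
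\]
The basis dual to the $\alpha_i$ consists of the effective nef classes
\begin{gather*}
\Lambda_k=kE+\sum_{i<k}(k-i)\alpha_i\quad(1\le k\le7),\\
\Lambda_8=\tfrac13(2\Lambda_7-2\alpha_8-\alpha_9),\quad
\Lambda_9=\tfrac13(\Lambda_7-\alpha_8-2\alpha_9),\quad
\Lambda_{10}=\tfrac12(\Lambda_7-\alpha_{10}).
\end{gather*}
The anticanonical section $z^{42}$ cuts out $\Lambda_7$. Define the \emph{height} by $\hgt(D)=D\cdot\sum\Lambda_i$. On $E_{10}$ it is the sum of the coefficients in the basis $(\alpha_i)$.
\begin{center}
\begin{tabular}{|c|cccccccccc|}
\hline
$i$&1&2&3&4&5&6&7&8&9&10\\ \hline
$\Lambda_i^2$&0&2&6&12&20&30&42&18&4&10\\
$\Lambda_i\cdot E$&0&1&2&3&4&5&6&4&2&3\\
$\hgt(\Lambda_i)$&30&61&93&126&160&195&231&153&76&115\\ \hline
\end{tabular}
\end{center}
\end{parag}

\begin{parag}\label{p:special}
Let $q(v)$ be monic of degree $m\le2$, and consider the anticanonical pencil $f=\lambda q$ on $\widetilde\P$. We resolve it to a $K3$ pencil $Z(f,q)$ as follows.

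(a) Suppose its general member is smooth. The base curve is $\Lambda_7-mE$ plus the $m$ fibres over the roots of $q$, which are integral of arithmetic genus one. By \ref{p:blow},
\[
\rho=251-29m,\qquad h=m,\qquad M=E_{10}.
\]

(b) Otherwise $q$ has a double root, and the general member is singular only at the singular point of the Weierstrass cubic over that root. The terms $y^2$, $x^3$ and $\lambda q$ show that this point is $A_1$ or $A_2$. Blow it up in $\widetilde\P$. The general member becomes smooth and stays anticanonical, with an exceptional conic $B$, $B^2=-2$. The base curve becomes $\Lambda_7-2E+2B'$, where $B'\sim E-B$ is the smooth rational transform of the cubic. Hence
\[
\rho=194,\qquad h=0,\qquad M=E_{10}\oplus\mathbf ZB.
\]

A $K3$ pencil is \emph{special} if it is birational over $\P^1$ to some $Z(f,q)$, for a suitable coordinate on $\P^1$.
\end{parag}

\begin{prop}\label{P:special}
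Let $(Y,S)$ be a $K3$ pair such that some $Z(Y,C)$ is special. If $h^0(-K_Y)\ge4$, then $\rho(Y)\le191$. If $-K_Y$ is nef and big, then $\rho(Y)\le190$, with equality only if $-K_Y^3=2$ and $|-K_Y|$ has a base curve.
\end{prop}

\begin{proof}
We may replace $S$ by a general member of the pencil.

In case (a), Lemma~\ref{L:h} gives $\sum p_a(C_i)\le m\le2$. A curve $C_i$ different from the $\alpha_j$ is a non-negative combination of the $\Lambda_j$, of square $0$ or $2$. Its class is thus $E$ or $\Lambda_2$. The latter is impossible, because $\Lambda_2\cdot E=1$ would make $C_i$ a section. So $\hgt(L)\le\ell+29m$, and
\[
\rho(Y)=251-29m-\ell\le251-\hgt(L).
\]
If $h^0(L)\ge3$, the moving part of $|L|$ is a nef class in $M$ other than $0$ and $E$, so $\hgt(L)\ge60$. If $L$ is nef and big, then $\hgt(L)\ge61$. Equality holds only for $L=\Lambda_2=2E+\alpha_1$, which has $\alpha_1$ as a fixed curve.

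In case (b), all $C_i$ are $(-2)$-curves with class in $M$. We claim they are among the $\alpha_j$, $B$ and $B'$. Any other integral curve in $M$ has class $D-bB$, with $D\in E_{10}$ nef and $0\le2b\le D\cdot E$. The table and the Hodge index theorem give $D^2\ge(D\cdot E)^2$, so its square is non-negative.

A non-zero nef sum of at most four of these curves must contain $B$ and $B'$, since otherwise its support is negative definite. Besides $B$, only $\alpha_1$ meets $B'$, and intersecting with the components leaves only $B+B'$ and $2(B+B')$. Thus $\ell\ge4$ if $h^0(L)\ge3$, and $\ell\ge5$ if $L$ is nef and big. As $\rho(Y)=194-\ell$, we are done.
\end{proof}

\section{Components of a degenerate fibre}\label{S:local}

We use adjunction and log canonical centres as in \cite{Ko2}, and the following result.

\begin{thm}[{\cite[Thm.~1.8]{Bi}}]\label{T:birkar}
Let $(X,\Delta)$ be $\Q$-factorial and dlt, and $X\to T$ a projective contraction. Suppose $K_X+\Delta\sim_\Q D$ over $T$, where $D$ is effective and vertical, and that every prime divisor of $T$ is the image of a prime divisor not contained in $D$. Then a minimal model program over $T$ terminates and contracts exactly the components of $D$.
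\end{thm}

This section is local over the base of a $K3$ pencil. Let $F=\{t=0\}$ be a fibre, and $\Omega$ a $3$-form generating $K_Z$ near $F$. For a divisorial valuation $u$ put $A(u)=1+\ord_u\Omega$. Since $Z$ is terminal, the components of $F$ are the $u$ with $u(t)>0$ and $A(u)=1$. Let $\eps\in(0,1]$ be the log canonical threshold of $F$.

\begin{prop}\label{P:model}
Let $N$ be sufficiently divisible, $t=s^N$, and let $G=\langle g\rangle$ act by $g^*s=e^{2\pi i/N}s$. The base change of $Z$ has a $G$-equivariant model $\X$ with reduced central fibre $\X_0$, such that:
\begin{enumerate}
\item $s^{-N\eps}\Omega$ generates $K_\X+\X_0$;
\item $(\X,\X_0)$ has simple normal crossings near the double curves, and elsewhere $\X_0$ has Du Val singularities;
\item the stabilizer of a triple point preserves each component through it.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem~\ref{T:birkar} to a log resolution, with its reduced fibre as boundary. We get a $\Q$-factorial dlt model $(Z',F')$ crepant to $(Z,\eps F)$, where $F'$ is the reduced fibre. Its normalized base change $\X'$ has reduced fibre and satisfies (1). Over the points lying on a single component of $F'$ the pair is plt, so $\X'_0$ is Du Val.

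Where three components meet, $(Z',F')$ has simple normal crossings. Where exactly two meet, so has the local abelian cover on which both are Cartier: their intersection there is a minimal log canonical centre, hence a smooth curve. Over these points $\X'$ is therefore analytically toric, $s$ is a monomial, and stabilizers act through the torus. By (1), $\X'$ is locally either $\{xy=s^k\}\times\A^1$ or given by the cone over a lattice triangle. Unimodular subdivisions, chosen once for each $G$-orbit, give $\X$.
\end{proof}

\begin{parag}\label{p:kulikov}
Let $V$ be obtained from $\X_0$ by minimally resolving the Du Val points, and let $V^\circ$ be the complement of the double curves. The residue $\omega_V$ of $s^{-N\eps}\Omega$ satisfies $g^*\omega_V=e^{-2\pi i\eps}\omega_V$. By simultaneous resolution, $V$ is the central fibre of a Kulikov model. Let $\mathsf N$ be the logarithm of the monodromy around $s=0$. Then $\chi(V^\circ)=24$, and there are three types (see \cite{FS}).

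\emph{Type I.} $V$ is a $K3$ surface and $\mathsf N=0$.

\emph{Type II.} $V$ is a chain $V_0,\dots,V_m$ with elliptic double curves. The ends are rational. Each inner $V_i$ is a $\P^1$-bundle over an elliptic curve, blown up successively at points of two disjoint sections. One has $\mathsf Nx=m((x\cdot e)e'-(x\cdot e')e)$, with $e,e'$ a basis of a primitive isotropic lattice.

\emph{Type III.} Each component $V_i$ is rational, its double curves form an anticanonical cycle $D_i$, and the dual complex is a sphere. If there are $m$ triple points, there are $2+m/2$ components. One has $\mathsf Nx=(x\cdot e')e-(x\cdot e)e'$, with $e$ primitive isotropic, $e\cdot e'=0$ and $e'^2=m$.

The \emph{width} $w$ of $F$ is respectively $0$, $m/N$ and $\sqrt{2m}/N$. By the formulas for $\mathsf N$, it is independent of $N$.

Suppose an automorphism $\sigma$ multiplies local coordinates at a fixed point by $e^{2\pi ia_1}$ and $e^{2\pi ia_2}$, with $0\le a_i<1$. Its \emph{age} there is $a_1+a_2$. For $\sigma\in G$, let $j(\sigma)$ be the number of $G$-orbits of components of $\Fix(\sigma)\cap V^\circ$ of age less than $1$. The ages of $g^d$ are congruent to $-d\eps$ modulo $1$.
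\end{parag}

\begin{prop}\label{P:count}
The fibre $F$ has at most $\sum_{1\le d\le1/\eps}j(g^d)$ components. Equality holds if $\X_0$ has no Du Val points.
\end{prop}

\begin{proof}
Let $u$ be a component of multiplicity $d$. Its log discrepancy for $(\X/G,\X_0/G)$ is $1-d\eps\in[0,1)$. We may assume $d\mid N$. On an extension of $u$ to $\X$, the value of $s$ then generates the value group, so the centre is not in a double curve.

Near a smooth point of $\X_0$ the quotient pair is toric, and every divisor of log discrepancy less than $1$ is toric. So if $u$ is centred there, it is monomial, with weights $(a_1,a_2,d/N)$ given by the action of $g^d$ along a fixed component. Such a valuation has $A=a_1+a_2+d\eps$, which is $1$ exactly when the age is less than $1$. This proves the statement away from the Du Val points.

Let $u_1,\dots,u_k$ be the components centred at a Du Val point $\xi$. Near $\xi$ consider
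\begin{equation}\label{E:W}
\W=\{(p,s',\tau)\in\X\times\A^2:\ s(p)=s'\tau\}/G,
\end{equation}
where $G$ acts on $s'$ as on $s$ and fixes $\tau$. Over $\tau\ne0$ this is $(\X/G)\times\Gm$, and the fibre $\tau=0$ is $\W_0=(\X_0\times\A^1)/G$. Let $\Delta$ be the boundary induced on the quotient by $(1-\eta)\{s'=0\}$, with $\eta>0$ small. Then $(\W,\W_0+\Delta)$ is plt, and each $E_i=u_i\times\Gm$ has log discrepancy close to $1-u_i(t)\eps<1$.

Extract exactly the $E_i$, on a $\Q$-factorial model \cite[Cor.~1.4.3]{BCHM}. Its central fibre $\W_0'$ is normal and Cartier. By the negativity lemma the divisors $E_i|_{\W_0'}$ are linearly independent. They thus have at least $k$ components $\Gamma$, all centred at $(\xi,0)$.

No such $\Gamma$ lies in the strict transform of $\Delta$, since the coefficients through $\Gamma$ would then add up to more than $2$. Off this strict transform, the relative $3$-form $\tau^{-N\eps}\Omega$ has no zeros or poles. So its restriction $s'^{N\eps}\omega_V\wedge ds'/s'$ has order $0$ along each $\Gamma$. By the toric argument, applied to $(V\times\A^1)/G$, the $\Gamma$ give distinct terms of the sum, represented by fixed components over $\xi$.
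\end{proof}

We write $b_*$ for the sum of the Betti numbers.

\begin{lemma}\label{L:smith}
Let $\sigma$ be an automorphism of finite order of a smooth projective surface $T$ with torsion free cohomology. Then $b_*(\Fix\sigma)\le b_*(T)$.
\end{lemma}

\begin{proof}
For prime order this is Smith's inequality. In general, let $\sigma$ act on the fixed locus of a power of prime order, and use that a non-trivial automorphism of a curve of genus $\gamma$ has at most $2\gamma+2$ fixed points.
\end{proof}

\section{A theta inequality}\label{S:theta}

\begin{prop}\label{P:theta}
For every $K3$ pencil,
\[
\sum_{p\in\P^1}\Bigl(1-\eps_p+\frac{w_p}{4\pi}\Bigr)\le1.
\]
\end{prop}

\begin{proof}
Let $\omega$ be a local holomorphic period vector. Put $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\Theta=-dd^c\log(\omega\cdot\bar\omega)\ge0$. The direct image of $\omega_{Z/\P^1}$ has degree $1$. By Proposition~\ref{P:model}, its local generator has Hodge norm $|t|^{\eps-1}$ up to logarithmic factors. Hence $\sum(1-\eps_p)+\int\Theta=1$. It remains to prove $4\pi\int\Theta\ge\sum w_p$, and we may assume that some $w_p$ is positive.

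Let $T$ be the local system given by the transcendental lattice of a very general fibre. For $v\in T_{\mathbf R}$, let $v_+$ be its projection to the positive plane, and set
\[
R_v=2\pi v_+^2=\frac{4\pi|v\cdot\omega|^2}{\omega\cdot\bar\omega},\qquad
\|v\|^2=2v_+^2-v^2,\qquad
\xi_v=e^{\pi v^2}\int_{R_v}^\infty e^{-x}\frac{dx}x .
\]
Here $\|\cdot\|$ is a Euclidean norm.

No non-zero real $v$ has $v\cdot\omega\equiv0$. Indeed, such vectors form a negative definite local system, so they are killed by all conjugates of a non-zero $\mathsf N$. The common kernel of these conjugates is a sum of isotypic components of $T_\Q$, hence a proper Hodge substructure by Deligne's semisimplicity theorem \cite{De}. It vanishes because the transcendental lattice is irreducible.

Normalize $\omega$ at a given point so that $\omega'=d\omega/dt$ is orthogonal to $\bar\omega$. Off the zeros of $v\cdot\omega$ we have $dd^c\log R_v=\Theta$, and differentiation gives $dd^c\xi_v=\psi_v$, where
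\[
\psi_v=\bigl(4\pi|v\cdot\omega'|^2-\|\omega'\|^2\bigr)e^{-\pi\|v\|^2}\,
\frac{i\,dt\wedge d\bar t}{2\pi\,\omega\cdot\bar\omega}.
\]
The zeros contribute negative point masses, so $dd^c\xi_v\le\psi_v$ as currents. Note that $\psi_0=-\Theta$.

The Fourier transform of $(4\pi x^2-1)e^{-\pi x^2}$ is its negative, so the same holds for $v\mapsto\psi_v$. With $\kappa=|\det T|^{-1/2}$, Poisson summation gives $\sum_T\psi_v=-\kappa\sum_{T^\vee}\psi_v$. Equivalently,
\[
\Theta=\sum_{v\in T^\vee\setminus0}a_v\psi_v,
\]
where $a_v=1$ for $v\in T$ and $a_v=\kappa/(1+\kappa)$ otherwise.

Put $\Xi=\sum_{v\ne0} a_v\xi_v$. We have $\xi_v\le e^{-\pi\|v\|^2}\log(1+R_v^{-1})$. Moreover $\log|v\cdot\omega|$ is bounded in $L^1_{\rm loc}$ as $v$ runs over a sphere in $T_{\mathbf R}$. So the series converges in $L^1_{\rm loc}$ over the locus of smooth fibres. Thus $\Xi$ is single valued and non-negative, and $dd^c\Xi\le\Theta$.

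Near a degenerate fibre let $y=\frac1{2\pi}\log|t|^{-1}$. We claim that $\Xi\ge(w-o(1))y$. By the nilpotent orbit theorem, $\omega=\exp(\zeta\mathsf N)a(s)$, with $a$ holomorphic and $\operatorname{Im}\zeta=y/N$.

In type II, the formula for $\mathsf N$ gives
\[
\omega\cdot\bar\omega\sim4wy\,\bigl|\operatorname{Im}\bigl((a\cdot e)(\bar a\cdot e')\bigr)\bigr|.
\]
So $\langle e,e'\rangle\subset T$ projects to a lattice of convergent shape and covolume $\sim1/(2wy)$ in the positive plane. The function $x\mapsto\int_{2\pi|x|^2}^\infty e^{-u}du/u$ has integral $1/2$ over $\mathbf R^2$. The terms of $\Xi$ indexed by this lattice therefore form a Riemann sum asymptotic to $wy$.

In type III, $\omega\cdot\bar\omega\sim(wy)^2|a\cdot e|^2$, so $e_+$ has length $\sim\sqrt2/(wy)$. The same function has integral $\sqrt2$ over $\mathbf R$, so the multiples of $e$ contribute $\sim wy$. The claim follows.

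Now test $dd^c\Xi\le\Theta$ against the function which equals $1$ away from the degenerate fibres, and near each of them decreases linearly from $1$ to $0$ on $y_0\le y\le y_1$. Writing $\Xi_p(y)$ for the circle averages around $p$, we get
\[
4\pi\int\Theta\ \ge\ \sum_p\frac{\Xi_p(y_1)-\Xi_p(y_0)}{y_1-y_0}.
\]
Let $y_1\to\infty$.
\end{proof}

\section{Fibres of types II and III}\label{S:cusps}

Consider the action of $g$ on the residues of $\omega_V$. In type II these are $1$-forms on an elliptic curve, so $\eps$ has denominator $1,2,3,4$ or $6$. In type III they are constants defined up to sign, so $\eps\in\{1,\frac12\}$.

\begin{prop}\label{P:cusps}
Let $F$ be a fibre of type II or III of a $K3$ pencil, with $c+1$ components and $\eps\ne\frac16$. Then
\[
c\le169\Bigl(1-\eps+\frac w{4\pi}\Bigr).
\]
\end{prop}

\begin{proof}
We prove the following bounds.
\begin{center}
\begin{tabular}{|c|c|l|}
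\hline
type&$\eps$&upper bound for $c$\\ \hline
II&$1$&$w$\\
II&$5/6,\ 3/4,\ 2/3$&$25+4w$\\
II&$1/2$&$26+6w$\\
II&$1/3$&$52+12w$\\
II&$1/4$&$78+20w$\\
III&$1$&$1+w^2/4$, and $0$ if $w<1$\\
III&$1/2$&$29+3w^2$\\ \hline
\end{tabular}
\end{center}
They imply the statement, since $w\le4\pi\eps$ by Proposition~\ref{P:theta} and $169/4\pi>13$.

\emph{Type II.} Let $\sigma=g^d$, and suppose first that $\theta=1-d\eps>0$. We have $\sum\chi(V_i)=24$. If $\sigma$ reverses the chain, its fixed points in $V^\circ$ lie on a middle component $V_i$. Each end has $\chi\ge3$, so Lemma~\ref{L:smith} gives $j(\sigma)\le\chi(V_i)+8\le26$.

Otherwise $\sigma$ has $\nu=1,2,3,4$ fixed points on each double curve, according as $\theta$ has denominator $6,4,3,2$. An end $V_i$ contributes at most $\chi(V_i)-1$ to $j(\sigma)$. This follows from Lemma~\ref{L:smith}, as a fixed point on the double curve is either isolated, and not counted, or on a fixed curve.

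In the inner components the fixed locus lies in $\nu$ chains of rational curves, made of fibres of the rulings. Orient such a chain, and let $\sigma$ multiply the coordinate on its $k$-th curve by $e^{2\pi ia_k}$. We can choose the real numbers $a_k$ so that they increase by $d/N$ across each double curve, and by $\theta$ across each node of a fibre. A fixed component of age less than $1$ is then either a curve with $a_k\in\mathbf Z$, or a node of a fibre with an integer strictly between $a_k$ and $a_{k+1}$. Their number is at most one plus the total increase. The fibres of an inner $V_i$ have $\chi(V_i)$ nodes in all. Adding up,
\[
j(\sigma)\le22+\nu(dw+1)\le26+\nu dw .
\]

If $d\eps=1$, then $j(\sigma)$ counts orbits of components on which $\sigma$ is trivial. If there is one, $\sigma$ is trivial on all double curves, and its rotation number on the rulings increases by $d/N$ from one component to the next. So $j(\sigma)\le dw+1$. Proposition~\ref{P:count} now gives the first five lines.

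\emph{Type III, $\eps=1$.} After a small analytic modification we may assume that $Z$ is analytically factorial \cite{Kaw}. The local branches of $F$ are then Cartier. Since $(Z,F)$ is log canonical, at most three pass through a point, and three branches have simple normal crossings. Let $n_3$ be the number of points with three branches.

Assume $c>0$. On each normalized component the conductor is anticanonical and log canonical. It is a cycle of rational curves, because in type III no minimal log canonical centre is a curve. Attach to each component a polygon, with a side for each curve of the cycle and a corner for each node. Glue the sides as they are glued in $F$; a side glued to itself is folded at its midpoint. We obtain a closed connected surface with $c+1$ faces. Its vertices have valence at most $3$, and at most $n_3$ of them have valence $3$. Its Euler number is at most $2$, so $c+1\le2+n_3/2$.

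The $2+w^2N^2/4$ components of $V$ are exactly the log canonical places of $(\X,\X_0)$ on which $s$ has value $1$. A point with three branches yields $N^2/2+O(N)$ of them, namely the monomial valuations with positive weights of sum $N$. Letting $N$ grow gives $n_3\le w^2/2$, so $c\le1+w^2/4$.

If $n_3>0$ we also get $w\ge1$. If $n_3=0$, some corner lies on exactly two branches, say $t=z_1z_2$. It is a log canonical centre, so the curve $z_1=z_2=0$ has a node there. Thus $Z$ is locally $xy=\phi(z_1,z_2)$ with $\phi(0)=0$. The valuations monomial in $(z_1,z_2,x)$ with weights $(a,N-a,b)$, where $0<b<\min(a,N-a)$, give $N^2/4+O(N)$ components of $V$. Again $w\ge1$.

\emph{Type III, $\eps=\frac12$.} The orbits counted by $j(g^2)$ give distinct components of a minimal model of the base change of degree $2$. That fibre has threshold $1$ and width $2w$. The previous argument was local, so $j(g^2)\le2+w^2$.

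Let $V_i$ be $g$-invariant, and put $Q_i=\chi(V_i\setminus D_i)\ge0$. Since $g$ reverses the orientation of $D_i$, its square preserves all curves and nodes of $D_i$. If $g^2\ne1$ on $V_i$, it has finitely many fixed points off $D_i$, because it preserves $\omega_V$. By the Lefschetz formula there are at most $\chi(V_i)-\chi(D_i)=Q_i$.

If $g^2=1$ on $V_i$, we use Smith's inequality on $V_i\setminus D_i$, with coefficients modulo $2$. This surface has $b_3=0$. If $Q_i>0$, a toric model shows that $b_1\le1$, so $b_*\le Q_i+2$. If $Q_i=0$, it is a torus with $b_*=4$, and each fixed component is a curve with $b_*\ge2$. In both cases there are at most $Q_i+2$ fixed components.

Hence $j(g)\le24+2j(g^2)$, and $c\le23+3j(g^2)\le29+3w^2$.
\end{proof}

The excluded value can be avoided by choosing the pencil.

\begin{lemma}\label{L:sixth}
Let $(Y,S)$ be a $K3$ pair with $h^0(-K_Y)\ge3$. For some $C\in|L|$, the pencil $Z(Y,C)$ has no fibre of type II with $\eps=\frac16$.
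\end{lemma}

\begin{proof}
Suppose that every line through $[S]$ has a member $D$ giving such a fibre. By Proposition~\ref{P:theta}, it has no other member with $\eps\le\frac16$. The pair $(Y,\frac16D+\frac56S)$ is crepant to the corresponding pair on $Z(Y,C)$. The set $\mathcal H$ of $D\ne S$ for which it is not klt is closed, since it contains no smooth member. It meets each line through $[S]$ exactly once. So $\mathcal H$ is a hyperplane, of positive dimension, and the pair is log canonical for all $D\in\mathcal H$.

Take a log resolution of $Y$, $S$ and the base ideal of $\mathcal H$, and let $D\in\mathcal H$ be general. Since the fibre has type II, two divisors of coefficient $1$ meet along a curve $\Gamma$, which is a minimal log canonical centre. With its different, $\Gamma$ is isomorphic to a double curve of the dlt model $(Z',F')$ of Proposition~\ref{P:model}. As $F'$ is reduced, this different has coefficients of the form $1-1/k$.

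A point of $\Gamma$ on the moving part of $D$ would have coefficient $\frac16$. So the moving part is trivial on $\Gamma$. Then the moving part of some $D'\in\mathcal H$ contains $\Gamma$, and $(Y,\frac16D'+\frac56S)$ is not log canonical, a contradiction.
\end{proof}

\section{Explicit computations with automorphisms}\label{S:aut}

Let $V$ be a projective $K3$ surface, and $g$ an automorphism of finite order $N$ with $g^*\omega_V=e^{-2\pi i\eps}\omega_V$, where $0<\eps<1$. Let $G=\langle g\rangle$ act on $\P^1$ by $g^*s=e^{2\pi i/N}s$. An \emph{isotrivial pencil} for $(V,g)$ is a $K3$ pencil $Z_0$ with a $\Gm$-action which is equivariantly birational to $(V\times\P^1)/G$ over $\P^1/G$. We take $\lambda=s^{-N}$ as base coordinate. Replacing $g$ by $g^{-1}$ exchanges $0$ with $\infty$, and $\eps$ with $1-\eps$.

\begin{prop}\label{P:aut}
Suppose that $\eps\le\frac12$ and $\rho(Z_0)\ge191$. Then $N=42-6m$ with $m\in\{0,1,2\}$, $\eps=1/N$, and $V$ is birational to
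\[
y^2=x^3+v^7+v^m,\qquad g(v,x,y)=(\zeta^6v,\zeta^{14}x,\zeta^{21}y),\quad\zeta=e^{2\pi i/N}.
\]
In particular, $Z_0$ is birational over $\P^1$ to $Z(y^2-x^3-v^7,\,v^m)$.
\end{prop}

\begin{proof}
Let $r$ be the rank of $H^2(V,\mathbf Z)^G$. By \eqref{E:rho} and Proposition~\ref{P:count}, $\rho(Z_0)$ equals
\begin{equation}\label{E:R}
R=r-1+\sum_{d\eps\le1}j(g^d)+\sum_{d(1-\eps)\le1}j(g^{-d}).
\end{equation}
Write $\eps=a/n$ in lowest terms; then $\varphi(n)\le20$. In Steps 1--4 we assume $N=n$ and $a=1$.

\emph{Step 1: a formula for $R$.} For $\sigma\ne1$, the ages of $\sigma$ and $\sigma^{-1}$ at an isolated fixed point are different from $1$ and add up to $2$. Hence
\begin{equation}\label{E:pair}
j(\sigma)+j(\sigma^{-1})=\chi(\Fix(\sigma)/G)+2\gamma(\sigma),
\end{equation}
where $\gamma(\sigma)$ is the total genus of the curves in $\Fix(\sigma)/G$. The left side is at most $24$, by Lemma~\ref{L:smith}. This excludes $n=2$. For $n\ge3$, the second sum in \eqref{E:R} is the number $J\le12$ of curves fixed by $g$. So $R\le32+12(n-1)$, and $n\ge15$.

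Put $\beta=\sum_{\sigma\ne1}\gamma(\sigma)$ and
\[
I=\sum_{\sigma\in G}\chi(\Fix(\sigma)/G)=\frac1n\sum_{d,k=1}^n\tr\bigl(g^{\gcd(d,k)}\bigr),
\]
with traces taken on $H^*(V)$. Then
\begin{equation}\label{E:2R}
2R=I+r-2+2J+2\beta .
\end{equation}
The number $W=I+\tr(g)+r+2$ is additive in the characteristic polynomial of $g$ on $H^*(V)$. A factor $X^b-1$ contributes $n/b$ to $I$. By M\"obius inversion, the cyclotomic factors contribute to $W$ as follows, $\mu$ now being the M\"obius function:
\begin{equation}\label{E:weights}
W(\Phi_1)=n+2,\qquad
W(\Phi_k)=\mu(k)+\frac nk\prod_{p\mid k}(1-p)\le\frac{n+3}6\,\varphi(k)\quad(k>1).
\end{equation}

\emph{Step 2: $\beta\le3$ and $W\ge380$.} Let $\Gamma$ be a curve whose pointwise stabilizer $\langle\sigma\rangle$ has order $k\ge2$, and whose image in $V/G$ has genus $\gamma\ge1$.

Suppose $\Gamma$ is elliptic. Then $G$ preserves the fibration $|\Gamma|$, and $\sigma$ acts non-trivially on its base. So $G$ preserves $\Gamma$, acts on it by translations, and acts faithfully on the base. The Weierstrass coefficients of the Jacobian fibration, of degrees at most $8$ and $12$, are then polynomials in the $n$-th power of the coordinate. They are thus constant, which is absurd.

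So $\Gamma$ has genus $p\ge2$, and it is $G$-invariant by the Hodge index theorem. The section ring of $\mathcal O_V(\Gamma)$, modulo the equation $x_0$ of $\Gamma$, is the canonical ring of $\Gamma$. Linearize $\sigma$ so that it acts trivially on this quotient. Generators and relations lift invariantly, so $x_0$ enters the relations only through $x_0^k$. It must enter, since $V$ is not ruled. The degrees of the relations of a canonical ring now give $k\le6$ if $p=2$, and $k\le4$ if $p\ge3$. Hurwitz's formula for a cyclic group gives $n/k\le2p-2$. As $n\ge15$, we get $p\ge3$ and $k\le4$.

There is at most one such curve. Indeed, an invariant $1$-form on $\Gamma$ is the residue of a $G$-invariant $2$-form with a simple pole on $\Gamma$. That form vanishes to order at least $k'-1$ along a second curve $\Gamma'$. So $\Gamma-(k'-1)\Gamma'$ is an effective class, and symmetrically. This forces $k=k'=2$. Then $\Gamma$ and $\Gamma'$ are fixed by the same involution, hence disjoint, contrary to the Hodge index theorem.

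Thus $\beta=(k-1)\gamma$ if $\Gamma$ exists, and $\beta=0$ otherwise. Also all curves fixed by $g$ are rational, so $2J\le\tr(g)$. Then \eqref{E:2R} gives
\[
2R\le W-4+2\beta .
\]
Suppose $\gamma\ge2$. We have $p-1\ge(\gamma-1)n/k$, and $p\le11$ by Lemma~\ref{L:smith}, so $\beta\le9$. The same lemma gives $\tr(\sigma)\le24-4p$, whence $r+2\le24-2p\le22-n/2$. By \eqref{E:weights},
\[
W\le4(n+3)+\tfrac1{12}(44-n)(5n+9)<325,
\]
so $R<170$. Therefore $\gamma\le1$ and $\beta\le3$, and $R\ge191$ gives $W\ge380$.

\emph{Step 3: the invariant lattice.} Write the characteristic polynomial as $\Phi_1^{r+2}\Phi_n\Pi$. By \eqref{E:weights},
\[
380\le W\le W_0-\frac{5n+9}6\deg\Pi,\qquad W_0=(24-\varphi(n))(n+2)+W(\Phi_n).
\]
One has $W_0\le366$ for $n=15,\dots,22$, for $n=25,\dots,28$, and for $n=32$, $33$, $34$, $38$, $40$, $44$, $50$, $54$, $66$. The remaining values are these.
\begin{center}
\begin{tabular}{|c|cccccc|}
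\hline
$n$&24&30&36&42&48&60\\ \hline
$W_0$&418&503&458&515&402&488\\
bound for $\deg\Pi$&1&4&2&3&0&2\\ \hline
\end{tabular}
\end{center}
The sublattice $T=\ker\Phi_n(g)$ of $H^2(V,\mathbf Z)$ has signature $(2,\varphi(n)-2)$. The resultant of $\Phi_n$ and $\Phi_k$ is a unit unless $n/k$ is a prime power. So $T$ is unimodular unless $\Pi$ has such a factor $\Phi_k$. Similarly, the discriminant of the invariant lattice divides $\Phi_n(1)\Pi(1)=\Pi(1)$. Recall that the signature of an even unimodular lattice is divisible by $8$.

For $n=24,48,60$, the lattice $T$ would be unimodular, which its signature forbids.

For $n=36,42$ with $T$ not unimodular there are three cases. The case $(n,\Pi)=(36,\Phi_4)$ has $W=373$, and $(42,\Phi_6\Phi_2)$ has $W=376$. In the case $(42,\Phi_6)$ the invariant lattice would be unimodular of signature $(1,7)$. So $T$ is unimodular and $\operatorname{Pic}V=E_{10}$. The diagram of the ten $(-2)$-curves has no symmetry, so $g$ acts trivially on $\operatorname{Pic}V$.

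For $n=30$, $\Pi$ must contain $\Phi_6$ or $\Phi_{10}$. The cases $\Phi_6\Phi_3$ and $\Phi_6\Phi_2^2$ have $W=365$ and $354$. For $\Pi=\Phi_6$ the invariant lattice would be unimodular of signature $(1,11)$. There remain $\Phi_6^2$, $\Phi_{10}$ and $\Phi_6\Phi_2$. The invariant lattice is then unimodular of signature $(1,9)$, or has signature $(1,10)$ and discriminant $2$. So it is $U\oplus E_8$ or $U\oplus E_8\oplus A_1$.

Thus $n\in\{30,36,42\}$, and the invariant lattice contains $U\oplus E_8$.

\emph{Step 4: the equation.} Write $U=\langle E,\alpha\rangle$ with $E^2=0$, $\alpha^2=-2$, $E\cdot\alpha=1$, and $\alpha+3E$ in the positive cone. A general invariant real class near $\alpha+3E$ is made ample by a unique element of the Weyl group, which therefore commutes with $g$. So we may assume that $\alpha+3E$ is nef. Then $E$ and $\alpha$ are the fibre and a section of an invariant elliptic fibration, and $E_8$ gives an invariant fibre of type $\mathrm{II}^*$.

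Put this fibre at $v=\infty$. The Weierstrass equation is $y^2=x^3+p_4(v)x+p_7(v)$, with $\deg p_4\le4$ and $p_7$ monic of degree $7$ without $v^6$ term. The action of $g$ is diagonal, and the same on $y^2,x^3,v^7$. It is therefore $(\zeta^6,\zeta^{14},\zeta^{21})$ for some $\zeta$. As $dv\wedge dx/y$ is multiplied by $\zeta^{-1}$, we have $\zeta=e^{2\pi i/n}$. The only other monomial allowed is $v^m$, of weight $42-n$. It occurs because the Weierstrass model is Du Val, and we can scale its coefficient to $1$.

\emph{Step 5: $N=n$ and $a\ge2$.} The elements $g^d$ with $d\eps\le1$, and $g^{-1}$, are distinct. By \eqref{E:R}, $R$ is then at most its value for the generator with $a=1$. So $n\in\{30,36,42\}$ and $\beta\le3$, whence $a\ge5$ and $d\le8$. A factor $\Phi_k$ contributes $\sum_{b\mid\gcd(k,d)}\mu(k/b)\le1$ to $\chi(\Fix(g^d)/G)$, and there are at most $17$ factors. By \eqref{E:pair}, $R\le19+8\cdot17+6<191$, a contradiction.

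\emph{Step 6: $N>n$.} The subgroup of order $N/n$ of $\Gm$ acts trivially on the base and on $N^1(Z_0)$, and preserves $\Omega$. The quotient has Gorenstein canonical singularities and the same Picard number. Its terminalization is an isotrivial pencil for the $K3$ surface birational to $V/\langle g^n\rangle$. By the previous steps, $n\in\{30,36,42\}$. Keum proved that $\varphi(N)\le20$ \cite{Ke1}, which leaves only $N=60$, $n=30$. He also proved that $N=60$ implies $n=12$ \cite{Ke2}. So this case does not occur.
\end{proof}

\section{The degeneration argument}\label{S:deg}

Let $Z$ be a $K3$ pencil whose fibre $F$ at $\infty$ has type I, with $\eps<1$. Take $\X$, $V$, $g$ as in \S\ref{S:local}. Dividing by the subgroup which acts trivially on $V$, we may assume that $N$ is the order of $g$ on $V$.

\begin{prop}\label{P:deg}
There is a normal fourfold $\cZ$, projective over $\P^1_\lambda\times\A^1_\tau$, with a $\Gm$-action giving $\lambda$ and $\tau$ the weights $N$ and $1$, such that:
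\begin{enumerate}
\item the fibre $\tau=1$ is birational to $Z$ over $\P^1$;
\item the fibre $\cZ_0=\{\tau=0\}$ has Gorenstein canonical singularities, and its $\Q$-factorial terminalization $Z_0$ is an isotrivial pencil for $(V,g)$;
\item $\rho(Z)\le\rho(Z_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t$ be a coordinate on the base of $Z$ with $F=\{t=0\}$, and let $\Omega$ have a simple pole along $t=\infty$. On $Z\times\Gm$ put $\lambda=\tau^N/t$. Choose a smooth equivariant model, projective over $\P^1\times\A^1$, with the same generic fibre. Regard $\Psi=\tau^{-N\eps}d\tau\wedge\Omega$ as a rational section of $K+\{\lambda=0\}$.

We claim that every divisorial valuation $u$ over this model satisfies
\begin{equation}\label{E:plt}
1+\ord_u\Psi>u(\tau),
\end{equation}
with a single exception $u_0$, for which $\ord_{u_0}\Psi=0$ and $u_0(\tau)=1$. Over $\tau\ne0$ this is clear. Near $\{\tau=0,\lambda\ne0\}$ use the model $\W$ of \eqref{E:W}, with $\lambda=s'^{-N}$. Before dividing by $G$, it is a family of Du Val surfaces, and $\Psi$ is $s'^{N\eps-1}$ times a generator of its canonical sheaf. So the claim holds there, with $u_0=\W_0$.

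Finally let $u(\lambda)>0$ and $u(\tau)>0$. Here the section is represented by the form $\lambda\Psi=\tau^{N(1-\eps)}d\tau\wedge\Omega/t$. The pair $(Z\times\A^1,\ Z\times0+\eps F\times\A^1)$ is log canonical, so
\[
1+\ord_u(\lambda\Psi)-u(\tau)\ge(1-\eps)\bigl(Nu(\tau)-u(F)\bigr).
\]
This is positive, since $u(F)=\max(0,Nu(\tau)-u(\lambda))$. The claim is proved.

The divisor of $\Psi$ is thus effective and vertical. Over each prime divisor of the base there is a divisor along which $\Psi$ does not vanish: $u_0$ over $\tau=0$, and a divisor of $Z\times\Gm$ elsewhere. Theorem~\ref{T:birkar} gives a $\Q$-factorial terminal model $\cZ$ on which $\Psi$ has no zeros. The program is equivariant because $\Gm$ is connected.

By \eqref{E:plt}, $\cZ_0$ is the reduced divisor $u_0$, and $(\cZ,\cZ_0)$ is plt. Adjunction gives (2). The fibre $\tau=1$ is a $K3$ pencil birational to $Z$, so it has Picard number $\rho(Z)$. Its divisors extend to $\Q$-Cartier divisors on $\cZ$. An extension which is numerically trivial on $\cZ_0$ is so on every fibre. This proves (3).
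\end{proof}

\begin{thm}\label{T:pencil}
Let $Z$ be a $K3$ pencil with $\rho(Z)\ge191$, having no fibre of type II with $\eps=\frac16$. Then $Z$ is special.
\end{thm}

\begin{proof}
If all reducible fibres had type II or III, then \eqref{E:rho} and Propositions~\ref{P:theta} and \ref{P:cusps} would give $\rho(Z)\le21+169=190$. So there is a reducible fibre $F$ of type I. It has $\eps<1$ by Proposition~\ref{P:count}. Put it at $\infty$, and take $\cZ$ and $Z_0$ as above. Proposition~\ref{P:aut} applies to $g$ or to $g^{-1}$.

Let $Z^*=Z(y^2-x^3-v^7,\,v^m)$ be the resulting special pencil. Its fibre $S_0$ over $0$ is irreducible. If $\eps>\frac12$, Proposition~\ref{P:count} shows that $F$ has at most as many components as $S_0$, a contradiction. So $\eps=1/N$ with $N=42-6m$, and $\Gm$ acts on $v,x,y,\lambda$ with weights $6,14,21,N$.

\emph{We first describe an open subset of $\cZ_0$.} The surface $S_0$ is normal with trivial canonical class, and has one singular point $o$. For $m\le1$ this is the vertex of $y^2=x^3+v^7$. For $m=2$ it is the vertex of $y_1^2=vx_1^3+v^5$, where $x_1=x/v$ and $y_1=y/v$.

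A curve of negative square on $S_0$ is $\Gm$-invariant, and it is smooth by adjunction. The closures of the orbits through $o$ are singular monomial curves, except, when $m=2$, the exceptional curve $B_0=\{v=y_1=0\}$. So the negative curves are the $\alpha_i$, together with $B_0$ and $B'$ if $m=2$. Each has a multiple which is the limit of an effective divisor on the general fibre.

Let $H$ be the transform on $Z^*$ of the pull-back to $Z_0$ of an ample divisor of $\cZ_0$. It is nef on the fibres over $\lambda\ne0,\infty$, hence non-negative on the curves just listed. It is also $\Q$-effective on $S_0$. So $H$ is nef over $\A^1_\lambda$, hence semiample there, and it defines a morphism $Z^*\to\cZ_0$ over $\A^1_\lambda$.

This morphism is an isomorphism near $o$, unless $m=2$ and it contracts $B_0$. In that case it does not contract $B'$, since $(B'+2B_0)^2=0$. It then agrees near $B_0$ with the blow-down to the coordinates $v,x,y$. Let $o'$ be the image of $o$. Near $o'$ the threefold $\cZ_0$ is one of the following:
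\begin{enumerate}
\item[(i)] the hypersurface $y^2-x^3-v^7=\lambda v^m$;
\item[(ii)] $\A^3$ with coordinates $v,x_1,y_1$ of weights $6,8,15$, and $\lambda=y_1^2-vx_1^3-v^5$.
\end{enumerate}

\emph{We now lift the equation.} All weights on the cotangent space of $\cZ$ at $o'$ are positive. An invariant affine neighbourhood of $o'$ is therefore the spectrum of a positively graded ring, whose quotient by $\tau$ is the ring of (i) or (ii). Lift the generators and the relation homogeneously, and set $\tau=1$.

In case (i) the equation acquires terms of weight less than $42$. Those involving $\lambda$ are the $\lambda v^i$ with $i<m$. So it reads $f=\lambda q$, as in \ref{p:special}.

In case (ii), the expression for $\lambda$ acquires terms of weight less than $30$. Translating $v$ removes $x_1^3$, and the other new terms have degree at most $2$ in $x_1,y_1$. Multiply by $v^2$ and put $x=vx_1$, $y=vy_1$. We get $f=\lambda v^2$. In both cases $Z$ is special.
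\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $Y\to X$ be a $\Q$-factorial terminalization. Then $Y$ is Gorenstein and weak Fano, hence rationally connected. We have $\rho(Y)=\operatorname{rk}\operatorname{Cl}(X)+e(X)$ and $h^0(-K_Y)=3-\frac12K_Y^3\ge4$. Assume $\rho(Y)\ge190$.

By theorems of Reid and Shin (see \cite[\S\S2--3]{JR}), a general $S\in|-K_Y|$ is a smooth $K3$ surface, with one exception. In the exceptional case $-K_Y^3=2$, the base locus is a single singular point of $Y$, and $S$ has an ordinary double point there.

Suppose $S$ is smooth, and choose $C$ by Lemma~\ref{L:sixth}. Then $\rho(Z(Y,C))\ge191$, so this pencil is special by Theorem~\ref{T:pencil}. In particular $Y$ is rational. Proposition~\ref{P:special} gives $\rho(Y)=190$, $-K_Y^3=2$, and a base curve.

In the exceptional case the base point has the form $xy+z^2+w^k=0$. Its blow-up $Y'$, with the strict transform of $S$, is a $K3$ pair with $h^0(-K_{Y'})\ge4$. The same argument shows that $Y'$ is rational and $\rho(Y)+1=\rho(Y')\le191$.

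Sharpness is shown in Example~\ref{Ex:sharp}.
\end{proof}

\section{Examples}\label{S:ex}

\begin{example}\label{Ex:sharp}
Let $S\subset\widetilde\P$ be a smooth anticanonical surface as in \ref{p:P}, so that $L=\Lambda_7$. The divisor $\Lambda_7-\Lambda_2$ is a sum of $231-61=170$ of the smooth curves $\alpha_i$, counted with multiplicity. Blow them up in turn, each on the strict transform of $S$. We obtain a smooth projective threefold $Y$ with $-K_Y\sim S$ and $-K_Y|_S=\Lambda_2$. As $\Lambda_2$ is nef, so is $-K_Y$, and $-K_Y^3=\Lambda_2^2=2$. Thus $Y$ is weak Fano, with $\rho(Y)=20+170=190$.
\end{example}

\begin{example}
Every $\Lambda_7-\Lambda_i$ is a sum of curves $\alpha_j$. The same construction gives smooth weak Fano threefolds with $\rho=251-\hgt(\Lambda_i)$ for $i\ge2$.
\begin{center}
\begin{tabular}{|c|ccccccccc|}
\hline
$-K_Y^3$&2&4&6&10&12&18&20&30&42\\
$\rho(Y)$&190&175&158&136&125&98&91&56&20\\ \hline
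\end{tabular}
\end{center}
We do not know whether these values are maximal in degrees greater than $2$.
\end{example}

\begin{example}
Blow up the base curve $\alpha_1$ in Example~\ref{Ex:sharp}. The result has $L=2E$, so its anticanonical class is nef but not big, with $h^0(-K)=4$ and $\rho=191$. Both bounds in Proposition~\ref{P:special} are therefore sharp, and bigness cannot be dropped from Theorem~\ref{T:main}.
\end{example}

\begin{thebibliography}{99}
\bibitem{Bi} C. Birkar, Existence of log canonical flips and a special LMMP, Publ. Math. IH\'ES 115 (2012).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem{BL} C. Birkar, S.-J. Lee, A Picard rank bound for base surfaces of elliptic Calabi--Yau 3-folds, arXiv:2507.06317.
\bibitem{CJR} C. Casagrande, P. Jahnke, I. Radloff, On the Picard number of almost Fano threefolds with pseudo-index $>1$, arXiv:math/0603090.
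\bibitem{CHNP} A. Corti, M. Haskins, J. Nordstr\"om, T. Pacini, Asymptotically cylindrical Calabi--Yau 3-folds from weak Fano 3-folds, Geom. Topol. 17 (2013).
\bibitem{DS} T. Dedieu, E. Sernesi, Deformations and extensions of Gorenstein weighted projective spaces, arXiv preprint, March 2021.
\bibitem{De} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).
\bibitem{DN} G. Della Noce, A note on the Picard number of singular Fano 3-folds, arXiv:1301.2558.
\bibitem{EGT} P. Engel, F. Greer, S. Tayou, Mixed mock modularity of special divisors, arXiv:2301.05982.
\bibitem{FS} R. Friedman, F. Scattone, Type III degenerations of $K3$ surfaces, Invent. Math. 83 (1986).
\bibitem{HN} L. H. Halle, J. Nicaise, Motivic zeta functions of degenerating Calabi--Yau varieties, Math. Ann. 370 (2018).
\bibitem{IR} Y. Ito, M. Reid, The McKay correspondence for finite subgroups of $\mathrm{SL}(3,\mathbf C)$, in Higher-dimensional complex varieties, de Gruyter, 1996.
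\bibitem{JR} P. Jahnke, I. Radloff, Gorenstein Fano threefolds with base points in the anticanonical system, arXiv:math/0404156.
\bibitem{JZZ} C. Jiang, T. Zhang, Y. Zou, A canonical Fano threefold has degree $\le72$, arXiv:2510.06856.
\bibitem{Kal} A.-S. Kaloghiros, The defect of Fano 3-folds, arXiv:0711.2186.
\bibitem{Kaw} Y. Kawamata, Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces, Ann. of Math. 127 (1988).
\bibitem{Ke1} J. Keum, Orders of automorphisms of $K3$ surfaces, arXiv:1203.5616.
\bibitem{Ke2} J. Keum, $K3$ surfaces with an order 60 automorphism and a characterization of supersingular $K3$ surfaces with Artin invariant 1, arXiv:1204.1711.
\bibitem{Ko1} J. Koll\'ar, Flops, Nagoya Math. J. 113 (1989).
\bibitem{Ko2} J. Koll\'ar, Singularities of the minimal model program, Cambridge Univ. Press, 2013.
\bibitem{KMMT} J. Koll\'ar, Y. Miyaoka, S. Mori, H. Takagi, Boundedness of canonical $\Q$-Fano 3-folds, Proc. Japan Acad. 76 (2000).
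\bibitem{KL} A. Kovalev, N.-H. Lee, $K3$ surfaces with non-symplectic involution and compact irreducible $G_2$-manifolds, Math. Proc. Cambridge Philos. Soc. 151 (2011).
\bibitem{Ku} S. Kudla, Central derivatives of Eisenstein series and height pairings, Ann. of Math. 146 (1997).
\bibitem{KM} S. Kudla, J. Millson, The theta correspondence and harmonic forms I, Math. Ann. 274 (1986).
\bibitem{Lee} N.-H. Lee, Mirror pairs of Calabi--Yau threefolds from mirror pairs of quasi-Fano threefolds, J. Math. Pures Appl. 141 (2020).
\bibitem{MM} S. Mori, S. Mukai, Classification of Fano 3-folds with $B_2\ge2$, Manuscripta Math. 36 (1981).
\bibitem{NS} Y. Namikawa, J. Steenbrink, Global smoothing of Calabi--Yau threefolds, Invent. Math. 122 (1995).
\bibitem{Pi} H. Pinkham, Deformations of algebraic varieties with $\Gm$ action, Ast\'erisque 20 (1974).
\bibitem{Pr} Yu. Prokhorov, On the degree of Fano threefolds with canonical Gorenstein singularities, Sb. Math. 196 (2005).
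\end{thebibliography}

\end{document}
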